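\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Divergence of the critical norm]{Divergence of the Critical Norm for Energy-Supercritical Klein-Gordon and Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing equation $u_{tt}-\Delta u+m^2u+|u|^{p-1}u=0$, $m\in\{0,1\}$, in dimension $d\geq4$. The power $p\geq3$ is energy-supercritical, and is either odd or larger than the critical regularity $s_c$. Without any symmetry assumption, we prove that either a solution is global and scatters, or its critical Sobolev norm tends to infinity at the end of its lifespan. The same holds for the weaker Besov norms $B^{s_c}_{2,q}\times B^{s_c-1}_{2,q}$ with $q<\infty$. It is false for $q=\infty$, already for the cubic Klein-Gordon equation in dimension nine. The main tool is an interaction Morawetz inequality, obtained by integrating the stress-energy tensor along parallel null lines.
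\end{abstract}
\maketitle

\begin{center}
\begin{minipage}{120mm}
{\small {\bf Key Words:} Klein-Gordon equation; wave equation; energy-supercritical; scattering; interaction Morawetz inequality.}\\
{\small {\bf AMS Classification:} 35L71, 35B40, 35B44, 35P25.}
\end{minipage}
\end{center}

\section{Introduction}

We consider real-valued solutions of the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
u_{tt}-\Delta u+m^2u+f(u)=0,\qquad (t,x)\in\R\times\R^d,\\
(u,u_t)(0)\in\mathcal H,
\end{cases}
\end{equation}
where $f(u)=|u|^{p-1}u$ and $m\in\{0,1\}$. Put $\alpha=\frac2{p-1}$ and $s_c=\frac d2-\alpha$. The space $\mathcal H$ is $H^{s_c}\times H^{s_c-1}$ if $m=1$, and $\dot H^{s_c}\times\dot H^{s_c-1}$ if $m=0$. Our standing assumption is
\begin{equation}\label{range}
d\geq4,\qquad p\geq3,\qquad s_c>1,\qquad p\text{ is an odd integer or }s_c<p.
\end{equation}
The last condition provides enough smoothness of $f$, and follows from the others when $d\leq8$. Thus \eqref{range} contains every supercritical power for $d=4$, and every odd supercritical power for $d\geq4$.

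When it is finite, the energy
$$E(u)=\int_{\R^d}e(u)\,dx,\qquad e(u)=\tfrac12\big(u_t^2+|\nabla u|^2+m^2u^2\big)+\tfrac1{p+1}|u|^{p+1},$$
does not depend on time. The change of scale
\begin{equation}\label{scale}
u(t,x)\mapsto K^{-\alpha}u(t/K,x/K)
\end{equation}
replaces $m$ by $m/K$ and preserves the $\dot H^{s_c}\times\dot H^{s_c-1}$ norm. Because $s_c>1$, the energy gives no control of this norm.

For $p>1+\frac4d$ and $s_c\leq1$, scattering for the defocusing Klein-Gordon equation in the energy space goes back to Brenner \cite{Br}, Ginibre and Velo \cite{GV} and Nakanishi \cite{Na}; see also \cite{IMN}. In the supercritical range, Miao and Zheng \cite{MZ} treated $m=1$, $p=3$, $d\geq5$. They proved that a solution is global and scatters provided it is bounded in $\mathcal H$ on its whole lifespan.

For the wave equation, results under the same hypothesis were obtained by Kenig and Merle \cite{KM} (radial, $d=3$), Killip and Visan \cite{KV1,KV2} (odd powers for $d=3$, and radial solutions in higher dimensions) and Bulut \cite{Bu1,Bu2} (cubic, $d\geq5$). Radial focusing problems are treated in \cite{DKM,DL}. These theorems say that the \emph{upper} limit of the critical norm of a non-scattering solution is infinite. It is conjectured that the norm actually tends to infinity. Duyckaerts and Roy \cite{DR} proved this for radial solutions in $\R^3$, and Duyckaerts and Yang \cite{DY} did so for a weaker norm in the same setting. The first two open questions listed in \cite{DY} ask whether this holds without symmetry, and whether the norm can be weakened.

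Non-scattering solutions of the real defocusing wave equation do exist. Cadiot, Ionescu and Palasek \cite{CIP} recently constructed discretely self-similar blowup, in particular for $p=3$, $d\geq9$. Shao, Wei and Zhang \cite{SWZ} obtained blowup for all $d\geq4$ and all large odd $p$.

To state our results we need some definitions. Let $\Lambda=(m^2-\Delta)^{1/2}$, $\vec u=\Lambda u-iu_t$, and $W(I)=L^{p-1}_t(I;L_x^{d(p-1)})$.

\begin{definition}[Solution]
A function $u:I\times\R^d\to\R$ is a solution if $(u,u_t)\in C(I;\mathcal H)$, $u\in W(J)$ for all compact $J\subset I$, and
\begin{equation}\label{duh}
\vec u(t)=e^{i(t-t_0)\Lambda}\vec u(t_0)+i\int_{t_0}^te^{i(t-t')\Lambda}f(u(t'))\,dt',\qquad t,t_0\in I.
\end{equation}
It is maximal if it has no proper extension. In that case we write $T_+=\sup I$.
\end{definition}

For $m=1$, $p=3$, the Strichartz estimates show that this is the class of solutions used in \cite{MZ}.

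\begin{definition}[Scattering]
A maximal solution scatters forward in time if $T_+=\infty$, $u\in W([0,\infty))$, and there is a solution $v$ of $v_{tt}+\Lambda^2v=0$ with $\|(u-v,u_t-v_t)(t)\|_{\mathcal H}\to0$ as $t\to\infty$.
\end{definition}

We write $\|\vec u\|_{\cB_q}$ for the norm of $(u,u_t)$ in $B^{s_c}_{2,q}\times B^{s_c-1}_{2,q}$, with homogeneous spaces if $m=0$; see \eqref{besov}. It decreases in $q$, and for $q=2$ it is equivalent to the norm of $\mathcal H$. Here is the main result.

\begin{theorem}\label{main}
Assume \eqref{range}, and let $m\in\{0,1\}$. For every maximal solution $u$ of \eqref{eq}, either $u$ scatters forward in time, or
$$\lim_{t\uparrow T_+}\|\vec u(t)\|_{\cB_q}=\infty\qquad\text{for every }2\leq q<\infty.$$
The same holds backward in time.
\end{theorem}

So a bound along a single sequence of times, in a weaker norm, can replace the uniform bound assumed in \cite{MZ,Bu1,Bu2}. This answers the two questions of \cite{DY} for the defocusing equation in the range \eqref{range}. For nonradial solutions with $p\neq3$, the conclusion appears to be new even under a uniform bound in $\mathcal H$. The restriction on $q$ cannot be removed.

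\begin{theorem}\label{sharp}
Let $(d,p)\in\{(9,3),(7,5),(6,7)\}$ and $m\in\{0,1\}$. There is a maximal solution of \eqref{eq} with compactly supported data such that
$$T_+<\infty,\qquad\sup_{0\leq t<T_+}\|\vec u(t)\|_{\cB_\infty}<\infty.$$
\end{theorem}

In particular, for $d=9$ the theorem of \cite{MZ} is false without an a priori bound. Theorem \ref{sharp} rests on the computer-assisted construction in \cite{CIP}; what we add is the mass term and the Besov bound. Theorem \ref{main} does not depend on \cite{CIP}. Its proof is based on a perturbed form of the following inequality.

\begin{theorem}\label{imthm}
Assume \eqref{range}, and let $u$ be a solution on $I$ with $\vec u\in C(I;L^2)$. Then
$$\int_I\iint_{\R^d\times\R^d}\frac{|u(t,x)|^{p+1}\,e(u)(t,x')}{|x-x'|}\,dx\,dx'dt\lesssim E(u)^2.$$
\end{theorem}

\begin{remark}
We do not settle the conjecture for $d=3$, for $p<3$, or for the focusing equation. We use $d\geq4$ in particular for the sign of $\Delta^2\jb y$ and for Hardy's inequality on $\R^{d-1}$. We use $p\geq3$ for the Strichartz norm $L^{p-1}_tL^\infty_x$ and in Proposition \ref{source}.
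\end{remark}

\noindent{\bf Outline of the proof of Theorem \ref{main}.}
We do not use concentration compactness. The central step is the following statement. Suppose that at one time the part of $u$ above frequency $K$ has small scale-invariant \emph{energy}, and the part below $K$ has small free evolution. Then the part below $K$ stays small, however large the critical norm of the high frequencies may become. If $\vec u(t_n)$ is bounded in $\cB_q$ with $q<\infty$ and $t_n\to T_+$, this applies backward from $t_n$, for each large $K$ and all large $n$. Letting $n\to\infty$ and then $K\to\infty$, we find that $u$ is small near $T_+$ in a critical Strichartz norm.

Splitting a solution in frequency and following the energy of one piece is in the spirit of Bourgain \cite{Bo}. The difficulty here is to control the action of the high frequencies on the low ones, globally in time, by the energy alone. This is the role of the interaction Morawetz inequality. After integration along parallel null lines, the conservation laws of \eqref{eq} resemble those of a Schr\"odinger equation on $\R^{d-1}$. This Galilean structure is familiar in light-front field theory \cite{Su}. It lets us apply the two-particle version of the Morawetz argument \cite{Mo} due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}; see also \cite{TVZ}. A different, equal-time interaction functional was used by Dodson \cite{Do} for the energy-critical wave equation in $\R^3$.

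Section 2 contains the linear and local theory. Section 3 proves the interaction Morawetz inequality, and Section 4 turns it into estimates for Duhamel terms. Theorems \ref{main} and \ref{sharp} are proved in Sections 5 and 6.

We end with some notation. Implicit constants depend only on $d$ and $p$ unless indicated. We write $z=(t,x)$, $\pa=\nabla_{t,x}$ and $2^*=\frac{2d}{d-2}$, and $B(z,R)$ is a closed ball in $\R^{1+d}$. In view of \eqref{scale}, we allow $m\in\{0\}\cup2^{\mathbb Z}$ from now on.

Let $P_{\leq N}$ have symbol $\varphi(\xi/N)$, where $0\leq\varphi\leq1$ is smooth, radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Let $P_{>N}=1-P_{\leq N}$. Frequencies $M,N$ range over $\cN_m=\{N\in2^{\mathbb Z}:N\geq m\}$. We put $P_N=P_{\leq N}-P_{\leq N/2}$ for $N>m$, and $P_m=P_{\leq m}$ if $m>0$. Further, $\tilde P_N=\sum_{N/2\leq M\leq2N}P_M$, and $\cP_N$ is the set consisting of $P_N$ and the $\pa_{x_j}\Lambda^{-1}P_N$. We define
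\begin{equation}\label{besov}
\|\phi\|_{\cB_q}=\big\|N^{s_c-1}\|P_N\phi\|_2\big\|_{\ell^q(\cN_m)}.
\end{equation}
Fix $s_1>s_c$, with $s_1<p$ unless $p$ is odd, and set
$$\beta=\frac{2(d-1)}{d-2}\leq3,\qquad\theta=\frac1{p+1-\beta},$$
$$\sigma=\min\Big\{s_c-1,\ s_1-s_c,\ \alpha-\theta,\ \frac d{p+1}-\alpha\Big\}.$$
Each of the inequalities $\theta<\alpha$ and $\alpha<\frac d{p+1}$ is equivalent to $s_c>1$, so $\sigma>0$. Finally, $[M,N]=\min\{M/N,N/M\}^\sigma$.

\section{Preliminaries}

\subsection{Linear estimates and local theory}

\begin{lemma}\label{kernel}
Let $m\leq1$ and $\Pi\in\cP_1$. Let $k(t,\cdot)$ be the convolution kernel of $e^{it\Lambda}\Pi$ or of $e^{it\Lambda}\Pi\Pi^*$. With $\lambda=1+m^2|z|$,
\begin{equation}\label{ker}
|k(z)|\lesssim\jb z^{-\frac{d-1}2}\lambda^{-\frac12}\Big\langle\frac{|x|-|t|}\lambda\Big\rangle^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
The bound is stable under convolution with Schwartz functions of $x$, so it suffices to treat $e^{it\Lambda}P_1$ for large $|z|$. If $m=1$, it is the stationary phase bound $\jb z^{-d/2}$.

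Let $m\leq\frac12$. The group speed lies in $[2^{-1/2},1]$, so $k$ decays rapidly unless $|t|/2\leq|x|\leq2|t|$. In that region, polar coordinates give
$$k(z)=|x|^{-\frac{d-1}2}\sum_\pm\int_{1/2}^2e^{i(t\pm|x|)\tau+im^2t\psi(\tau)}b_\pm(\tau,x)\,d\tau.$$
Here $\psi(\tau)=(\tau+\sqrt{m^2+\tau^2})^{-1}$, and the $b_\pm(\cdot,x)$ are bounded in $C_c^\infty$. Since $\psi''\simeq1$, van der Corput's lemma bounds each integral by $C\lambda^{-1/2}$. If $|t\pm|x||\gg\lambda$, two integrations by parts bound it by $C|t\pm|x||^{-2}$.
\end{proof}

By \cite{KT}, Bernstein's inequality and scaling, \eqref{ker} implies
\begin{equation}\label{str}
\|e^{it\Lambda}P_N\phi\|_{L^a_tL^b_x}\lesssim N^{\frac d2-\frac db-\frac1a}\|P_N\phi\|_2,\qquad a\geq2,\quad\frac2a+\frac{d-1}b\leq\frac{d-1}2.
\end{equation}
In particular, $\|e^{it\Lambda}\Lambda^{-1}\phi\|_{W(\R)}\lesssim\|\phi\|_{\cB_2}$.

We also use the fractional chain rule; see \cite{NO} and \cite[Chapter 5]{RS}. Let $F(v)=|v|^\gamma$ or $|v|^{\gamma-1}v$ with $\gamma\geq2$. Let $0<s<\gamma$, or let $s>0$ be arbitrary if $F$ is a polynomial. Then
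\begin{equation}\label{chain}
\|F(v)\|_{\dot B^s_{c,2}}\lesssim\|v\|_b^{\gamma-1}\|v\|_{\dot B^s_{a,2}},\qquad\frac1c=\frac1a+\frac{\gamma-1}b,\quad2\leq c\leq a<\infty.
\end{equation}
Apply this to $f'$ with $s=s_c-1$, $a=2^*$ and $b=d(p-1)$. With $\delta=\|u\|_W+\|v\|_W$, the product rule gives
$$\|f(u)-f(v)\|_{L^1\cB_2}\lesssim\delta^{p-1}\|\vec u-\vec v\|_{L^\infty\cB_2}+\delta^{p-2}\|(\vec u,\vec v)\|_{L^\infty\cB_2}\|u-v\|_W.$$
The usual contraction argument now yields a unique maximal solution for each datum in $\mathcal H$. The local existence time is uniform on compact subsets of $\mathcal H$, and $f(u)\in L^1_{loc}\cB_2$.

\subsection{A scattering criterion}
For $K\in\cN_m\cup\{\infty\}$, put
$$\|u\|_{X_K(I)}=\sup_{N\leq K}N^{-\frac1{p-1}}\|P_Nu\|_{L^{p-1}(I;L^\infty)},\qquad a_N=N^{s_c-1}\|P_N\vec u\|_{L^\infty(I;L^2)}.$$
The scaling \eqref{scale} turns $X_K$ into $X_1$.

\begin{lemma}[Nonlinear estimate]\label{nl}
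For a solution $u$ on $I$ and all $N\in\cN_m$,
$$N^{s_c-1}\|P_Nf(P_{\leq K}u)\|_{L^1L^2}\lesssim\|u\|_{X_K}^{p-1}\sum_{M\leq K}[M,N]\,a_M.$$
\end{lemma}

\begin{proof}
Let $\delta=\|u\|_{X_K}$. Then $\|P_{\leq M}u\|_{L^{p-1}L^\infty}^{p-1}\lesssim M\delta^{p-1}$ for $M\leq K$. Put $N'=\min\{N,K\}$. If $N>m$, then \eqref{chain} with $b=\infty$ gives
$$\|P_Nf(P_{\leq N'}u)\|_{L^1L^2}\lesssim N^{1-s_1}\delta^{p-1}\sum_{M\leq N'}M^{s_1-s_c}a_M.$$
If $N=m$, this follows from H\"older's inequality. For $N<M\leq K$ we have
$$\|f(P_{\leq M}u)-f(P_{\leq M/2}u)\|_{L^1L^2}\lesssim\delta^{p-1}M^{1-s_c}a_M.$$
Adding these bounds proves the lemma.
\end{proof}

\begin{lemma}\label{crit}
There is $\delta_0>0$ such that a maximal solution scatters forward in time whenever $\|u\|_{X_\infty([T_0,T_+))}\leq\delta_0$ for some $T_0<T_+$.
\end{lemma}

\begin{proof}
On $[T_0,T]$ with $T<T_+$ we have $(a_N)\in\ell^2$, because $f(u)\in L^1\cB_2$. By \eqref{duh} and Lemma \ref{nl},
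$$\|a_N\|_{\ell^2}\leq\|\vec u(T_0)\|_{\cB_2}+C\delta_0^{p-1}\|a_N\|_{\ell^2}.$$
For small $\delta_0$ this bounds $\|a_N\|_{\ell^2}$ uniformly in $T$. Hence the sequence $N^{s_c-1}\|P_Nf(u)\|_{L^1([T_0,T_+);L^2)}$ lies in $\ell^2$. It follows that $e^{-it\Lambda}\vec u(t)$ converges in $\cB_2$ as $t\uparrow T_+$, and the local theory forces $T_+=\infty$. Finally, $u\in W([T_0,\infty))$ by \eqref{str} and the Littlewood-Paley inequality.
\end{proof}

\section{Interaction Morawetz estimate}

\subsection{Admissible pairs}
We shall apply the estimate to a function that only solves \eqref{eq} approximately. Let $I=[t_-,t_+]$ be compact.

\begin{definition}
Let $w\in C(I;\dot H^1)$ be real with $\vec w\in C(I;L^2)$, and let $0\leq G\in C(I;L^1)$. Put
$$e=\tfrac12\big(|\pa w|^2+m^2w^2\big)+G.$$
The pair $(w,G)$ is admissible of size $\cE$ if there are $H,g\in L^1_tL^2_x$ and $0\leq\nu\in L^1_{t,x}$ such that
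\begin{gather}
w_{tt}+\Lambda^2w+H=g,\qquad\tfrac12wH-G\geq\tfrac12G-\nu,\label{adm1}\\
\sup_{t\in I}\int e\,dx+\|g\|_{L^1L^2}^2+\|\pa G-H\pa w\|_{L^1_{t,x}}+\|\nu\|_{L^1_{t,x}}\leq\cE.\label{adm2}
\end{gather}
\end{definition}

The rescaled pair
\begin{equation}\label{escale}
\tilde w(z)=R^{\frac{d-2}2}w(Rz),\qquad\tilde G(z)=R^dG(Rz)
\end{equation}
is admissible for the mass $Rm$. Only the last term of \eqref{adm2} changes, by the factor $R^{-1}$.

Let $\ell=w_t^2-e$, and define the symmetric tensor
$$T^{00}=e,\qquad T^{0j}=-w_t\,\pa_jw,\qquad T^{jk}=\pa_jw\,\pa_kw+\delta_{jk}\ell.$$
All densities, such as $T$, $G$, $w^2$ and $|\pa w|^2$, are extended by zero for $t\notin I$. By \eqref{adm1}, in the interior of the slab $\pa_aT^{ab}=\pm(g\,\pa_bw+\pa_bG-H\pa_bw)$. Hence on $\R^{1+d}$
\begin{equation}\label{div}
|\pa_aT^{ab}|\lesssim\mu:=|g||\pa w|+|\pa G-H\pa w|+e\,(\delta_{t_-}+\delta_{t_+}),\qquad\mu(\R^{1+d})\lesssim\cE.
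\end{equation}
Since $G\geq0$, the dominant energy condition holds:
\begin{equation}\label{dec}
T^{ab}\xi_a\xi'_b\geq0\quad\text{for }\xi=(1,-\omega),\ \xi'=(1,-\omega'),\ |\omega|,|\omega'|\leq1.
\end{equation}
A subscript $\ve$ denotes convolution with a nonnegative mollifier in $C_c^\infty(\R^{1+d})$. The smooth tensor $T_\ve$ satisfies \eqref{dec}, and \eqref{div} with $\mu_\ve$.

Define
$$E_R(z)=\int_{|x'-x|\leq R}e(t,x')\,dx',\qquad\Theta_R(z)=E_R(z)+\mu(B(z,R)).$$
We need two forms of the local energy inequality. Let $t\neq t_\pm$ and $\lambda>0$, and let $\tau$ be a $1$-Lipschitz function on $\R^d$. Then
\begin{gather}
E_R(z)\lesssim\int_{B(z,R+2)}(e\,dz'+d\mu),\label{loc}\\
\int_{B(z,R)\cap\{|t'-\tau(x')|\leq\lambda\}}G(z')\,dz'\lesssim\lambda\,\Theta_{2R}(z).\label{flux}
\end{gather}
For \eqref{loc}, compare with the times $t'$ such that $|t'-t|\leq1$, and average. For \eqref{flux}, apply the divergence theorem to $T^{a0}_\ve$ on the part of $\{|t'-t|+|x'-x|\leq2R\}$ between $\{t'=t\}$ and the graph of $\tau+c$. The lateral flux has the favorable sign, and the flux density $e+w_t\nabla w\cdot\nabla\tau$ through the graph is at least $G$. Then integrate over $|c|\leq\lambda$ and let $\ve\to0$.

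The goal of this section is the following proposition. Sums over $R$ are dyadic.

\begin{proposition}\label{im}
Let $(w,G)$ be admissible of size $\cE$. For all $z_0\in\R^{1+d}$ and $\varrho\geq1$,
\begin{gather}
\iint_{|z'-z-z_0|\leq\varrho}(G+w^2)(z)\,|\pa w(z')|^2\,dz\,dz'\lesssim_\varrho\cE^2,\label{im1}\\
\sum_{R\geq1}\frac1R\int G\,\Theta_R\,dz\lesssim\cE^2.\label{im2}
\end{gather}
The constants do not depend on $I$, $m$ or $z_0$.
\end{proposition}

\subsection{Integration along null lines}
Fix $\omega\in S^{d-1}$. Let $s=t-\omega\cdot x$, let $y\in\omega^\perp\simeq\R^{d-1}$ be the projection of $x$, and let $L=\pa_t+\omega\cdot\nabla$. For a density $h$, put
$$\overline h(s,y)=\int h\big(t,(t-s)\omega+y\big)\,dt.$$
This is the push-forward under $z\mapsto(s,y)$. It is defined for distributions supported in the slab, and $\overline{Lh}=0$. Set
$$\rho=\rho^\omega=\overline{((Lw)^2)_\ve},\qquad J=-\overline{(Lw\,\nabla_yw)_\ve},\qquad S=\overline{(\nabla_yw\otimes\nabla_yw)_\ve}.$$

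\begin{lemma}\label{null}
Uniformly in $\omega$, $\ve$, $s_0$ and $y_0$,
\begin{gather}
\int_{\R^{1+d}}\int_{\omega^\perp}\Big(\frac{G_\ve(z)}{\jb{y-y'}}+\frac{(w^2)_\ve(z)}{\jb{y-y'}^7}\Big)\rho(s+s_0,y'+y_0)\,dy'dz\lesssim\cE^2,\label{null1}\\
\int_{\R^{1+d}}\frac{G_\ve(z)}{\jb{y-y_0}}\,dz\lesssim\cE.\label{null2}
\end{gather}
\end{lemma}

\begin{proof}
{\bf Step 1: conservation laws.} We may take $\omega=e_1$. Then $T^{00}-2T^{01}+T^{11}=(Lw)^2$, and $T^{0k}-T^{1k}=-Lw\,\pa_kw$ for $k\geq2$. Pushing \eqref{div} forward gives
\begin{equation}\label{euler}
\pa_s\rho+\operatorname{div}_yJ=O(\overline{\mu_\ve}),\qquad\pa_sJ+\operatorname{div}_yS+\nabla_y\overline{\ell_\ve}=O(\overline{\mu_\ve}).
\end{equation}
The functions $\rho$, $J$, $S$, $\overline{\ell_\ve}$ and all their derivatives lie in $L^1_{s,y}$. Likewise, the $s$-derivative of $\int\overline{(T^{00}-T^{01})_\ve}\,dy$ has $L^1$ norm $O(\cE)$. Since $T^{00}-T^{01}\geq\frac12(Lw)^2+\frac12|\nabla_yw|^2$, we get
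\begin{equation}\label{mass}
\sup_s\int(\rho+|J|)\,dy\lesssim\cE.
\end{equation}

{\bf Step 2: the pressure.} Let $\underline L=\pa_t-\pa_1$, so that $\pa_t^2-\Delta=L\underline L-\Delta_y$. In the interior of the slab, \eqref{adm1} gives
$$\ell=\tfrac12L(w\underline Lw)-\tfrac14\Delta_y(w^2)+\big(\tfrac12wH-G\big)-\tfrac12wg.$$
After integration along null lines, the first term leaves only boundary terms. Hence
\begin{equation}\label{press}
\overline{\ell_\ve}\geq\tfrac12\overline{G_\ve}-\tfrac14\Delta_y\overline{(w^2)_\ve}-\overline{\pi_\ve},\qquad\pi:=\nu+|wg|+|w\underline Lw|(\delta_{t_-}+\delta_{t_+}).
\end{equation}
Let $a(y)=\jb y$ on $\R^{d-1}$. This function is convex, $|\nabla a|\leq1$ and $\Delta a\simeq\jb y^{-1}$. Since $d\geq4$,
$$-\Delta^2a=\frac{(d-2)(d-4)}{\jb y^3}+\frac{6(d-4)}{\jb y^5}+\frac{15}{\jb y^7}\geq\frac{15}{\jb y^7}.$$
Therefore, for all $s$ and $y'$,
\begin{equation}\label{press2}
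\int\Delta a(y-y')\,\overline{\ell_\ve}\,dy\geq c\int\Big(\frac{\overline{G_\ve}}{\jb{y-y'}}+\frac{\overline{(w^2)_\ve}}{\jb{y-y'}^7}\Big)dy-C\int\frac{\overline{\pi_\ve}}{\jb{y-y'}}\,dy.
\end{equation}
The integration by parts is justified by inserting a cutoff, since Hardy's inequality on $\R^{d-1}$ gives $\jb y^{-2}\overline{(w^2)_\ve}\in L^1_y$.

{\bf Step 3: the interaction functional.} Let unprimed quantities be evaluated at $(s,y)$, and primed ones at $(s+s_0,y'+y_0)$. Define
$$\mathcal M(s)=\iint\nabla a(y-y')\cdot(J\rho'-\rho J')\,dy\,dy'.$$
By \eqref{mass}, $|\mathcal M|\lesssim\cE^2$. By \eqref{euler},
\begin{align*}
\pa_s\mathcal M={}&\iint\pa_j\pa_ka(y-y')\big(S_{jk}\rho'+\rho S'_{jk}-2J_jJ'_k\big)\,dy\,dy'\\
&+\iint\Delta a(y-y')\big(\overline{\ell_\ve}\,\rho'+\rho\,{\overline{\ell_\ve}}'\big)\,dy\,dy'+\mathrm{Err}(s),
\end{align*}
where $\|\mathrm{Err}\|_{L^1}\lesssim\cE^2$ by \eqref{div} and \eqref{mass}. The Cauchy-Schwarz inequality gives $(J\cdot\xi)^2\leq\rho\,S(\xi,\xi)$ for all $\xi$, so the first integral is nonnegative.

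Apply \eqref{press2} to both terms of the second integral, and integrate in $s$. The two terms are symmetric, so \eqref{null1} follows once we show that $\int\Phi\,d\pi\lesssim\cE^2$. Here
$$\Phi(z)=\int\frac{\tilde\rho(t-x_1,y')}{\jb{y-y'}}\,dy',$$
and $\tilde\rho$ is an average of translates of $\rho$. By \eqref{mass},
$$\Phi\lesssim\cE,\qquad\Phi(z)^2\lesssim\cE\int\frac{\tilde\rho(t-x_1,y')}{\jb{y-y'}^2}\,dy'.$$
Hardy's inequality in $y$, for fixed $x_1$ and $y'$, now gives $\|w\Phi\|_{L^\infty L^2}\lesssim\cE^{3/2}$. Thus
$$\int\Phi\,d\pi\lesssim\cE\|\nu\|_{L^1}+\cE^{3/2}\big(\|g\|_{L^1L^2}+\|\pa w\|_{L^\infty L^2}\big)\lesssim\cE^2.$$
For \eqref{null2}, repeat this argument with $\mathcal M(s)=\int\nabla a(y-y_0)\cdot J\,dy$ and $\Phi=\jb{y-y_0}^{-1}$.
\end{proof}

\subsection{Return to time slices}

\begin{proof}[Proof of Proposition \ref{im}]
Let $(s_*,y_0)$ be the image of $z_0$. Integrate \eqref{null1} over $|s_0-s_*|\leq2\varrho$, and let $\ve\to0$. By Fatou's lemma we obtain \eqref{im1} with $(Lw)^2$ in place of $|\pa w|^2$. Summing over $\omega=\pm e_1,\dots,\pm e_d$ proves \eqref{im1}.

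For \eqref{im2}, let $E_R^\ve$ be defined with $e_\ve$ in place of $e$. We claim that for dyadic $K\geq1$,
\begin{multline}\label{kin}
E^\ve_R(z)\lesssim K^{-\frac{d-1}2}E^\ve_{4KR}(z)+\mu_\ve(B(z,4KR))\\
+\int_{S^{d-1}}\int_{|y'-y|\leq4KR}\rho^\omega(s,y')\,dy'd\omega,
\end{multline}
with a constant independent of $K$. We may take $z=0$. Let $\xi=(1,-\omega)$, and apply the divergence theorem to $j^a=T_\ve^{ab}\xi_b$ on
$$\{0\leq t\leq KR,\quad|x|\leq R+t,\quad\omega\cdot x\geq t\}.$$
By \eqref{dec}, the flux through the cone is directed inward. The outward flux density through the null plane is $((Lw)^2)_\ve$. Since $0\leq j^0\leq2e_\ve$, we find
\begin{multline*}
\int_{|x|\leq R,\ \omega\cdot x\geq0}j^0(0,x)\,dx\leq2\int_{|x|\leq(K+1)R,\ \omega\cdot x\geq KR}e_\ve(KR,x)\,dx\\
+\int_{|y'|\leq4KR}\rho^\omega(0,y')\,dy'+C\mu_\ve(B(0,4KR)).
\end{multline*}
Now integrate in $\omega$. The mean of $\omega$ over a hemisphere has length less than $1$, and the vector $(T^{0j}_\ve)_j$ has length at most $e_\ve$. So the left side becomes at least $cE_R^\ve(0)$. For $|x|\leq(K+1)R$, the cap $\{\omega:\omega\cdot x\geq KR\}$ has measure $O(K^{-(d-1)/2})$. The energy in $|x|\leq(K+1)R$ at time $KR$ is at most $E^\ve_{4KR}(0)+C\mu_\ve(B(0,4KR))$. This proves \eqref{kin}.

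The quantity $\Sigma=\sum_{R\geq1}R^{-1}\int G_\ve E^\ve_R\,dz$ is finite, since $G\in L^1_{t,x}$. Multiply \eqref{kin} by $R^{-1}G_\ve$, integrate, and sum over $R$. We use $\sum_{R\geq1}R^{-1}1_{|h|\leq4KR}\lesssim K\jb h^{-1}$. The second term on the right contributes $O(K\cE^2)$ by \eqref{null2} and \eqref{div}, and so does the third by \eqref{null1}. Hence
$$\Sigma\lesssim K^{-\frac{d-3}2}\Sigma+K\cE^2.$$
Fixing $K$ large gives $\Sigma\lesssim\cE^2$. The part of \eqref{im2} that involves $\mu$ has just been estimated as well, and Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{imthm}]
On compact subintervals, $f(u)\in L^1L^2$ because $u\in W\cap L^\infty L^{2^*}$. So $(u,\frac1{p+1}|u|^{p+1})$ is admissible with $H=f(u)$ and $g=\nu=0$. The energy is conserved, and the size is $E(u)$. Thus \eqref{im2} gives the theorem with $\jb{x-x'}$ in place of $|x-x'|$. Since $\nu=0$, the scaling \eqref{escale} allows us to replace this by $(R^2+|x-x'|^2)^{1/2}$. Now let $R\to0$.
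\end{proof}

\section{Waves generated by the high frequencies}

In this section $m\leq1$, and $(w,G)$ is admissible of size $\cE$ on $I$. We denote by $\cD$ any operator of the form
$$\cD F(t)=\int_I\chi(t,t')e^{i(t-t')\Lambda}F(t')\,dt',\qquad t\in I,\quad|\chi|\leq1.$$
This class contains the Duhamel operators and is closed under adjoints. Define $r\in(2,\infty]$ by $\frac1r=\frac12-\frac1{d-2}$. With $Q$ running over the unit lattice cubes of $\R^d$, put
$$\|F\|_Z=\big\|\,\|F(t)\|_{L^1(Q)}\big\|_{L^2_t\ell^{r'}_Q}.$$

\begin{lemma}\label{unit}
Let $\Psi=G+\Psi_0$ with $\Psi_0\geq0$, and let $D=\cE+\|\Psi_0\|_Z$. For $\Pi\in\cP_1$ and all complex $F$ with $|F|\leq\Psi$,
\begin{equation}\label{unit1}
\Big\|\int_Ie^{-it\Lambda}\Pi F\,dt\Big\|_2+\|\cD\Pi F\|_{L^2L^r}\lesssim D,\qquad\int\Psi\,|\cD\Pi F|\,dz\lesssim D^2.
\end{equation}
For each $N\geq1$ we also have $\|\int_Ie^{-it\Lambda}P_NF\,dt\|_2\lesssim_ND$.
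\end{lemma}

\begin{proof}
Write $F=F_0+F_1$ with $|F_0|\leq\Psi_0$ and $|F_1|\leq G$. Since $\tilde P_1$ has a Schwartz kernel,
\begin{equation}\label{zdual}
\|\tilde P_1F_0\|_{L^2L^{r'}}\lesssim\|\Psi_0\|_Z,\qquad\int\Psi_0|\tilde P_1\phi|\,dz\lesssim\|\Psi_0\|_Z\|\phi\|_{L^2L^r}.
\end{equation}
By \eqref{ker} and interpolation, $e^{it\Lambda}\Pi$ and $e^{it\Lambda}\Pi\Pi^*$ map $L^{r'}$ to $L^r$ with norm $O(\jb t^{-\frac{d-1}{d-2}})$. This is integrable in $t$, so Young's inequality gives the first bound of \eqref{unit1} for $F_0$.

We turn to $F_1$. Let $k$ be as in Lemma \ref{kernel}. Let $k_R$ be the restriction of $|k|$ to $R/2<|z|\leq R$, or to $|z|\leq1$ if $R=1$, and put $\lambda_R=1+m^2R$. Apply \eqref{flux} with $\tau(x')=t\pm|x'-x|$ and widths $2^j\lambda_R$, $j\geq0$. Together with \eqref{ker}, this gives
\begin{equation}\label{kR}
k_R*G(z)\lesssim R^{-\frac{d-1}2}\lambda_R^{1/2}\,\Theta_{4R}(\bar z)\qquad\text{for }\bar z\in B(z,R),\ \bar t\neq t_\pm.
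\end{equation}
Since $\lambda_R\leq2R$ and $d\geq4$, the coefficient here is $O(R^{-1})$. Taking $\bar z=z$ and using \eqref{im2}, we get $\int G\,(|k|*G)\,dz\lesssim\cE^2$. Therefore
$$\Big\|\int_Ie^{-it\Lambda}\Pi F_1\,dt\Big\|_2^2+\int G\,|\cD\Pi F_1|\,dz\lesssim\cE^2.$$

Next, combine \eqref{kR} with the bound $k_R\lesssim R^{-\frac{d-1}2}\lambda_R^{-1/2}$. This gives
$$(k_R*G)(z)^2\lesssim R^{1-d}\int_{B(z,R)}G\,\Theta_{4R}\,d\bar z,$$
and hence $\|k_R*G\|_{L^2L^\infty}\lesssim R^{-\frac{d-3}2}\cE$ by \eqref{im2}. Split $\cD=\sum_{R\geq1}\cD_R$ according to $R\leq\jb{t-t'}<2R$. Then
$$\|\cD_R\Pi F_1\|_{L^2L^\infty}\lesssim R^{-\frac{d-3}2}\cE,\qquad\|\cD_R\Pi F_1\|_{L^2L^2}\lesssim R\|\Pi F_1\|_{L^2L^2}\lesssim R\,\cE.$$
In the last step we used
$$\|\Pi F_1\|_{L^2L^2}^2\lesssim\int\sum_Q\|G\|_{L^1(Q)}^2dt\leq\int G\,E_{\sqrt d}\,dz\lesssim\cE^2.$$
By interpolation, $\|\cD_R\Pi F_1\|_{L^2L^r}\lesssim R^{-\frac1{d-2}}\cE$, which is summable. The first bound of \eqref{unit1} is proved.

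By \eqref{zdual} it follows that $\int\Psi_0|\cD\Pi F|\lesssim D^2$. For a suitable $F_2$ with $|F_2|\leq G$, the remaining term satisfies
$$\int G\,|\cD\Pi F_0|=\langle\cD\Pi F_0,F_2\rangle\leq\int\Psi_0|\cD^*\Pi F_2|\lesssim D^2.$$
The last assertion of the lemma follows from \eqref{escale} with $R=1/N$. This changes the size and the $Z$ norm by at most a power of $N$.
\end{proof}

The next lemma handles the region of small amplitude.

\begin{lemma}\label{zl}
We have $\||U|^\beta\|_Z\lesssim\cE^{\beta/2}$ in each of the following cases:
\begin{enumerate}
\item $U=P_{>R}w$ with $R\geq1$;
\item $m=1$, $U=w$ solves \eqref{eq}, and $G=\frac1{p+1}|w|^{p+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $\|U\|_{L^\infty H^1}^2\lesssim\cE$. Since $2(\beta-1)=2^*$, Sobolev's inequality gives
$$\int_Q|U|^\beta\lesssim\|U\|_{L^2(Q)}\|U\|_{H^1(Q)}\cdot\|U\|_{H^1(Q)}^{\frac2{d-2}}.$$
The last factor has norm $O(\cE^{\frac1{d-2}})$ in $L^\infty_t\ell_Q^{d-2}$. So it suffices to show that
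\begin{equation}\label{zgoal}
\int\sum_Q\|U\|_{L^2(Q)}^2\|U\|_{H^1(Q)}^2\,dt\lesssim\cE^2.
\end{equation}
Let $\varrho=\sqrt d+2$.

(1) The kernels of $P_{>R}$ and $P_{>R}\Delta^{-1}\nabla$ are measures of uniformly bounded total variation. So there is a positive measure $\kappa$ on $\R^d$, of mass $O(1)$, with
\begin{equation}\label{two}
U^2\lesssim\kappa*w^2,\qquad U^2+|\nabla U|^2\lesssim\kappa*|\nabla w|^2.
\end{equation}
By the second bound and \eqref{loc}, the left side of \eqref{zgoal} is at most a constant times
$$\sup_{z_0}\int U(z)^2\int_{B(z+z_0,\varrho)}\big(|\pa w|^2dz'+(G+w^2)\,dz'+d\mu\big)\,dz.$$
For the first term, use the first bound of \eqref{two} and \eqref{im1}. For the second, use the second bound of \eqref{two} and \eqref{im1}. The third is $O(\mu(\R^{1+d})\|U\|_{L^\infty L^2}^2)$.

(2) Multiply the equation by $\chi^2w$, where $\chi$ is a cutoff to $B(z,\varrho)$, and integrate by parts. The terms $\chi w\,\pa\chi\,\pa w$ are handled by the Cauchy-Schwarz inequality and the mass term. The boundary terms are controlled by $\mu$. We obtain
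$$\int_{B(z,\varrho)}(w^2+G)\,dz'\lesssim\int_{B(z,\varrho+1)}\big(|\pa w|^2dz'+d\mu\big).$$
Now \eqref{zgoal} follows from \eqref{loc} and \eqref{im1} as before.
\end{proof}

\begin{proposition}\label{source}
Let $U=P_{>1}w$, and assume $\cE\leq1$ and $|U|^{p+1}\lesssim G$. Let $N\leq1$, $D_N=N^{s_c-1+\sigma}\cE$ and $|F|\lesssim|U|^p$. Then
\begin{equation}\label{s1}
\Big\|\int_Ie^{-it\Lambda}P_NF\,dt\Big\|_2\lesssim D_N.
\end{equation}
Suppose further that $\phi$ is real and $\phi_{tt}+\Lambda^2\phi+F+F_0=0$ on $I$. For $t_0\in I$, put
$$b=\|\tilde P_N\vec\phi(t_0)\|_2+\|\tilde P_NF_0\|_{L^1L^2}+D_N.$$
Then
\begin{equation}\label{s2}
N^{-\frac1{p-1}}\|P_N\phi\|_{L^{p-1}L^\infty}\lesssim N^{s_c-1}b,\qquad\int|U|^p|\pa P_N\phi|\,dz\lesssim D_Nb.
\end{equation}
\end{proposition}

\begin{proof}
Distinguishing $|U|\geq N^\theta$ from $|U|<N^\theta$, we get
$$|U|^p\leq N^{-\theta}|U|^{p+1}+N^{1-\theta}|U|^\beta.$$
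Apply \eqref{escale} with $R=1/N$. The new pair has mass $m/N\leq1$ and size $\cE$, and
$$R^{\frac{d+2}2}|U(Rz)|^p\lesssim N^{\frac d2-1-\theta}\big(\tilde G+|P_{>R}\tilde w|^\beta\big)(z).$$
Note that $\frac d2-1-\theta\geq s_c-1+\sigma$. We apply Lemmas \ref{unit} and \ref{zl} and Bernstein's inequality, and scale back. For $\Pi\in\cP_N$ and all complex $F$ with $|F|\lesssim|U|^p$, this gives
\begin{gather*}
\Big\|\int_Ie^{-it\Lambda}\Pi F\,dt\Big\|_2+N^{-\frac{d-1}2}\|\cD\Pi F\|_{L^2L^\infty}\lesssim D_N,\\
\int|U|^p|\cD\Pi F|\,dz\lesssim D_N^2.
\end{gather*}
This contains \eqref{s1}. It also implies $\|\cD\Pi F\|_{L^\infty L^2}\lesssim D_N$. By interpolation and by duality, respectively,
$$\|\cD\Pi F\|_{L^{p-1}L^\infty}\lesssim N^{\frac d2-\frac1{p-1}}D_N,\qquad\int|U|^p|e^{it\Lambda}\Pi\psi|\,dz\lesssim D_N\|\tilde P_N\psi\|_2.$$
Now $P_N\phi=\operatorname{Re}\Lambda^{-1}P_N\vec\phi$ and $|\pa P_N\phi|\leq\sum_{\Pi\in\cP_N}|\Pi\vec\phi|$. Insert Duhamel's formula for $\vec\phi$. The bounds above and \eqref{str} give \eqref{s2}, where the term with $F_0$ is treated by Minkowski's inequality.
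\end{proof}

\section{Proof of the main theorem}

\subsection{Propagation of smallness}

\begin{proposition}\label{prop}
There is a constant $C_1$, and for each $A\geq1$ there is $\eta_0(A)>0$, with the following property. Let $m\leq\frac12$ and $0<\eta\leq\eta_0(A)$. Let $u$ be a solution on a compact interval $I\ni t_0$, and let $v$ be the free solution with the same data at $t_0$. Put $c_N=N^{s_c-1}\|P_N\vec u(t_0)\|_2$, and assume
\begin{equation}\label{hyp}
\sup_Nc_N\leq A,\qquad\sum_N[N,1]\,c_N\leq\eta,\qquad\|v\|_{X_1(I)}\leq\eta.
\end{equation}
Then $\|u\|_{X_1(I)}\leq C_1\eta$. Moreover, for every measurable $\chi$ with $|\chi|\leq1$,
\begin{equation}\label{extra}
N^{s_c-1}\Big\|\int_I\chi(t)e^{-it\Lambda}P_Nf(u)\,dt\Big\|_2\leq\begin{cases}C_1\eta,&N\leq1,\\C(N),&N>1.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1: an admissible pair.} Let $V=P_{\leq1}u$ and $U=P_{>1}u$. Fix a smooth function $\Gamma>0$ on $\R$ that is constant outside $[-1,1]$ and equals $\frac{(1+\tau)^{p+1}}{p+1}$ for $|\tau|\leq\frac12$. The function $\mathcal G(V,U)=|U|^{p+1}\Gamma(V/U)$ is of class $C^1$ on $\R^2$, and $|\nabla\mathcal G|\lesssim|U|^p$. Put
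$$G=\mathcal G(V,U)\simeq|U|^{p+1},\qquad H=\pa_U\mathcal G(V,U),\qquad g=-P_{>1/2}\big(f(u)-H\big).$$
Where $|V|<|U|/2$, we have $H=f(u)$. Considering this region and its complement separately, we get
\begin{equation}\label{rem}
|f(u)-f(V)-H|\lesssim|V|^{p-1}|U|.
\end{equation}
Since $U\in C(I;H^{s_c})\cap W(I)$, we have $G\in C(I;L^1)$ and $|U|^p\in L^1L^2\cap L^\infty L^1$. Also $g\in L^1L^2$, by \eqref{rem} and Lemma \ref{nl}. Let $w$ solve the linear problem
$$w_{tt}+\Lambda^2w+H=g,\qquad\vec w(t_0)=P_{>1/2}\vec u(t_0).$$
As $P_{>1}P_{>1/2}=P_{>1}$, the functions $P_{>1}w$ and $U$ solve the same Cauchy problem. So $P_{>1}w=U$, and $w=U+\zeta$ with $\zeta=P_{\leq1}w$. By the chain rule,
\begin{equation}\label{defect}
|\pa G-H\pa w|=|\pa_V\mathcal G\,\pa V-H\pa\zeta|\lesssim|U|^p\big(|\pa V|+|\pa\zeta|\big).
\end{equation}
By Young's inequality,
$$\tfrac12wH-G\geq\tfrac{p-1}2G-C(|V|+|\zeta|)|U|^p\geq\tfrac12G-\nu,$$
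where $\nu=C'(|V|+|\zeta|)^{p-1}U^2$. The functions $V$, $\zeta$, $\pa V$ and $\pa\zeta$ are bounded, so $(w,G)$ is admissible.

{\bf Step 2: the bootstrap.} For a compact interval $I'$ with $t_0\in I'\subset I$, let $\cE$ be the left side of \eqref{adm2} on $I'$, and let $\delta=\|u\|_{X_1(I')}$. Both are continuous in the endpoints of $I'$. For $\delta$, this is because $N^{-1}\|P_Nu(t)\|_\infty^{p-1}$ is bounded for $N\leq1$ and $t\in I$. By \eqref{hyp} and Bernstein's inequality,
$$\|\vec w(t_0)\|_2+\|U(t_0)\|_{p+1}\lesssim\sum_{N\geq1}\big(N^{1-s_c}+N^{\alpha-\frac d{p+1}}\big)c_N\lesssim\eta.$$
Thus $\cE\lesssim\eta^2$ and $\delta=0$ when $I'=\{t_0\}$. We shall prove that
\begin{equation}\label{boot}
\delta\leq\eta^{3/4},\quad\cE\leq\eta^{3/2}\qquad\Longrightarrow\qquad\delta\lesssim\eta,\quad\cE\lesssim\eta^2,
\end{equation}
with constants independent of $A$. By continuity, the conclusion then holds for $I'=I$. All norms below are taken on $I'$.

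{\bf Step 3: low frequencies.} Let $a_*=\sup_{N\leq1}a_N$, which is finite. By Lemma \ref{nl}, \eqref{rem} and $\|U\|_{L^\infty L^2}\lesssim\cE^{1/2}\leq1$,
\begin{equation}\label{good}
\|g\|_{L^1L^2}+\sup_{N\leq2}N^{s_c-1}\|P_N(f(u)-H)\|_{L^1L^2}\lesssim\delta^{p-1}(a_*+1).
\end{equation}
Combining this with \eqref{duh} and \eqref{s1}, we get
$$a_*\leq A+C\delta^{p-1}(a_*+1)+C\cE.$$
Hence $a_*\lesssim A$. Since $p\geq3$, the right side of \eqref{good} is $O(A\eta^{3/2})$. This is $O(\eta)$ if $\eta_0\leq A^{-2}$.

We apply \eqref{s2} with $F=H$ and $N\leq1$ three times:
$$\begin{array}{lll}
\phi=u-v,&F_0=f(u)-H,&b\lesssim N^{1-s_c}\eta;\\[2pt]
\phi=u,&F_0=f(u)-H,&b\lesssim N^{1-s_c}\big(\eta+\sum_{N/2\leq M\leq2N}c_M\big);\\[2pt]
\phi=w,&F_0=-g,&b\lesssim\eta.
\end{array}$$
The first choice gives $\delta\lesssim\eta$. The third gives $\|\zeta\|_{L^{p-1}L^\infty}\lesssim\eta$. Therefore $\|\nu\|_{L^1}\lesssim\eta^{p-1}\cE\leq\eta^2$. By \eqref{defect} and \eqref{hyp}, the second and third choices give
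$$\|\pa G-H\pa w\|_{L^1}\lesssim\cE\sum_{N\leq2}N^\sigma(\eta+c_N)\lesssim\cE\eta\leq\eta^2.$$

{\bf Step 4: the energy.} Integrating the formula for $\pa_aT^{a0}$, we find
$$\sup_t\int e\,dx\leq C\eta^2+\|g\|_{L^1L^2}\Big(2\sup_t\int e\,dx\Big)^{1/2}+\|\pa G-H\pa w\|_{L^1}.$$
Since $\|g\|_{L^1L^2}\lesssim\eta$, we conclude that $\cE\lesssim\eta^2$. This proves \eqref{boot}.

For $N\leq1$, the bound \eqref{extra} follows from \eqref{good} and \eqref{s1}. For $N\geq2$, we have $P_Nf(u)=P_N(H-g)$ and $|H|\lesssim G+|U|^\beta$, so it follows from Lemmas \ref{unit} and \ref{zl}.
\end{proof}

\subsection{Scattering at each frequency}
The next lemma requires no a priori bound.

\begin{lemma}\label{weak}
Let $m\in\{0,1\}$, and let $u$ be a solution on $[0,\infty)$. For every $N\in\cN_m$, the function $e^{-it\Lambda}P_N\vec u(t)$ converges in $L^2$ as $t\to\infty$. If $m=0$, then also
$$\lim_{N\to0}\ \sup_{t\geq0}N^{s_c-1}\|P_N\vec u(t)\|_2=0.$$
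\end{lemma}

\begin{proof}
We first show that for each $N$,
\begin{equation}\label{uncond}
\sup_{T>0}\ \sup_{|\chi|\leq1}\Big\|\int_0^T\chi(t)e^{-it\Lambda}P_Nf(u)\,dt\Big\|_2<\infty.
\end{equation}
If $m=1$, the pair $(u,\frac1{p+1}|u|^{p+1})$ has size $E(u)$ on every $[0,T]$, and $|f(u)|\leq|u|^{p+1}+|u|^\beta$. So Lemmas \ref{unit} and \ref{zl}(2) apply.

If $m=0$, let $A=1+\|\vec u(0)\|_{\cB_2}$ and $\eta\leq\eta_0(A)$. The numbers $N^{s_c-1}\|P_N\vec u(0)\|_2$ tend to zero as $N\to0$. Apply \eqref{scale} with a sufficiently small $K$. By \eqref{str}, the hypothesis \eqref{hyp} then holds with $t_0=0$ on every $[0,T]$. Thus \eqref{extra} gives \eqref{uncond}. Since $\eta$ is arbitrarily small, it also gives the last assertion of the lemma.

Suppose that $e^{-it\Lambda}P_N\vec u(t)$ does not converge. Then there are $c>0$ and disjoint compact intervals $I_1,I_2,\dots$ such that $h_j=\int_{I_j}e^{-it\Lambda}P_Nf(u)\,dt$ satisfies $\|h_j\|_2\geq c$. By the parallelogram law, some choice of signs gives $\|\sum_{j\leq n}\pm h_j\|_2^2\geq nc^2$. This contradicts \eqref{uncond}.
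\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\|\vec u(t_n)\|_{\cB_q}\leq A$ for some $q<\infty$, $A\geq1$ and $t_n\uparrow T_+$. We must show that $u$ scatters. Fix $\eta=\min\{\eta_0(A),\delta_0/C_1\}$. Let $v_n$ be the free solution with the same data as $u$ at $t_n$, and let $c_N^n=N^{s_c-1}\|P_N\vec u(t_n)\|_2$. By \eqref{str},
\begin{equation}\label{free}
N^{-\frac1{p-1}}\|P_Nv_n\|_{L^{p-1}(\R;L^\infty)}\leq C_2c^n_N.
\end{equation}
Along a subsequence, $c_N^n\to\bar c_N$ for each $N$. By Fatou's lemma $(\bar c_N)\in\ell^q$, so $\bar c_N\to0$ as $N\to\infty$. This is the only use of $q<\infty$. Choose $N_1\geq2$ such that
\begin{equation}\label{N1}
C_2\bar c_K<\eta\quad\text{and}\quad\sum_N[N,K]\,\bar c_N<\eta\qquad\text{for all }K\geq N_1.
\end{equation}

We claim that there is $T_0<T_+$ such that, for all large $n$,
\begin{equation}\label{T0}
\|v_n\|_{X_{N_1}([T_0,T_+))}\leq\eta.
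\end{equation}
If $T_+<\infty$, Bernstein's inequality bounds the left side by $CA\,(N_1(T_+-T_0))^{\frac1{p-1}}$, and the claim follows. If $T_+=\infty$, then by Lemma \ref{weak} and \eqref{free} only finitely many $N\leq N_1$ need to be considered. For each of them, $P_Nv_n$ converges in $L^{p-1}(\R;L^\infty)$, by Lemma \ref{weak} and \eqref{str}. So \eqref{T0} holds for large $T_0$.

Now fix a dyadic $K\geq N_1$. By \eqref{free}, \eqref{N1}, \eqref{T0} and dominated convergence, for all large $n$ we have
$$\sup_Nc^n_N\leq A,\qquad\sum_N[N,K]\,c_N^n\leq\eta,\qquad\|v_n\|_{X_K([T_0,t_n])}\leq\eta.$$
After the scaling \eqref{scale}, this is \eqref{hyp} at the right endpoint of the interval, with mass $m/K\leq\frac12$. Proposition \ref{prop} gives
$$\|u\|_{X_K([T_0,t_n])}\leq C_1\eta\leq\delta_0.$$
The time $T_0$ depends on neither $n$ nor $K$. Letting $n\to\infty$ and then $K\to\infty$, we get $\|u\|_{X_\infty([T_0,T_+))}\leq\delta_0$. By Lemma \ref{crit}, $u$ scatters.
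\end{proof}

\section{Failure at the endpoint}

\begin{proof}[Proof of Theorem \ref{sharp}]
{\bf Step 1: the profile.} We translate time so that the data are given at $t=-1$. We use the following facts from \cite[Theorem 1.1 and its proof in Section 2]{CIP}. There are numbers $0<\lambda<1<\rho_*$ and a smooth radial solution $u^*$ of the massless equation on $\{t<0,\ |x|<\rho_*|t|\}$. It satisfies $u^*(z)=\lambda^\alpha u^*(\lambda z)$, and $u^*(-1)\not\equiv0$ on the unit ball. Multiply its Cauchy data at $t=-1$ by a smooth radial cutoff that is supported in $|x|<\rho_*$ and equals $1$ on the unit ball. Then the resulting solution $\tilde u$ is smooth on $([-1,0]\times\R^d)\setminus\{0\}$.

Take the cutoff equal to $1$ on $B=\{|x|<\rho_1\}$, where $1<\rho_1<\rho_*$. Let
$$\mathcal C=\{-1\leq t\leq0,\ |x|\leq\rho_1-1-t\}.$$
Then $\lambda\mathcal C\subset\mathcal C$. By finite speed of propagation, $\tilde u=u^*$ on the part of $\mathcal C$ where $u^*$ is defined. So $\tilde u$ and $\lambda^\alpha\tilde u(\lambda\,\cdot)$ have the same Cauchy data on $\{-1\}\times B$, and they agree on $\mathcal C\setminus\{0\}$.

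{\bf Step 2: adding the mass.} We use a standard stable manifold argument; a similar device appears in \cite{SWZ}. Fix an integer $k>\frac d2+1$, and let $Y=H^k(B)\times H^{k-1}(B)$. We extend elements of $Y$ to $\R^d$ by a bounded linear operator, with supports in a fixed ball. The set
$$\Omega=\big\{(t,x)\in[-1,0]\times\R^d:\ t\leq-\lambda\ \text{ or }\ |x|\geq\tfrac\lambda2(\rho_1-1)+t\big\}$$
stays away from the origin. It contains the backward light cone, down to $t=-1$, of each of its points.

For small $(\phi,\kappa)\in Y\times\R$, the equation $u_{tt}-\Delta u+\kappa u+u^p=0$ with data $(\tilde u,\tilde u_t)(-1)+\phi$ has a solution $u[\phi,\kappa]$ on $\Omega$. To see this, cut $\tilde u$ off near the origin in the equation for $u-\tilde u$, and use the $H^k$ energy method. This solution is uniformly bounded in $H^k\times H^{k-1}$ on time slices, and depends smoothly on $(\phi,\kappa)$. Let $\Phi(\phi,\kappa)\in Y$ be the Cauchy data on $\{-1\}\times B$ of $\lambda^\alpha(u[\phi,\kappa]-\tilde u)(\lambda\,\cdot)$. Then $\Phi(0,0)=0$.

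Let $\mathcal A=D_\phi\Phi(0,0)$. It differs from the rescaled free evolution by a compact operator, since the Duhamel term of the smooth potential $p\tilde u^{p-1}$ gains one derivative. By the energy inequality, the rescaled free evolution multiplies the seminorm $\|(\nabla^k\phi^0,\nabla^{k-1}\phi^1)\|_{L^2(B)}$ of $\phi=(\phi^0,\phi^1)$ by at most $\lambda^{k-s_c}$. This seminorm is equivalent to the norm of $Y$ modulo a finite-dimensional invariant space of polynomials. So the essential spectral radius of $\mathcal A$ is at most $\lambda^{k-s_c}<1$.

Choose $\varrho$ with $\max\{\lambda^2,\lambda^{k-s_c}\}<\varrho<1$ such that the circle of radius $\varrho$ misses the spectrum of $\mathcal A$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle. Consider the system
$$\phi_n=\sum_{0\leq j<n}\mathcal A^{n-1-j}\Pi_-h_j-\sum_{j\geq n}\mathcal A^{n-1-j}\Pi_+h_j,\qquad h_j=\Phi(\phi_j,\lambda^{2j}\kappa)-\mathcal A\phi_j.$$
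Here $h_j=O(\|\phi_j\|^2+\lambda^{2j}\kappa)$, with Lipschitz constant $O(\|\phi_j\|+\kappa)$ in $\phi_j$. For small $\kappa\geq0$, the contraction principle gives a solution with $\|\phi_n\|_Y\lesssim\kappa\varrho^n$. It satisfies $\phi_{n+1}=\Phi(\phi_n,\lambda^{2n}\kappa)$.

{\bf Step 3: conclusion.} Define $u=u[\phi_0,\kappa]$ on $\Omega$, and
$$u=\lambda^{-n\alpha}u[\phi_n,\lambda^{2n}\kappa](\lambda^{-n}\,\cdot)\quad\text{on }\lambda^n(\Omega\cap\mathcal C),\qquad n\geq1.$$
These sets cover $([-1,0]\times\R^d)\setminus\{0\}$. By finite speed of propagation, the definitions agree on the overlaps. We obtain a compactly supported $H^k$ solution on $[-1,0)$ with $m^2=\kappa$. The $L^{d/\alpha}$ norm of $u(-\lambda^n)$ on the shrinking ball $\lambda^nB$ has a positive limit. Since $\dot H^{s_c}\subset L^{d/\alpha}$, the solution cannot be continued to $t=0$.

For fixed $t<0$, use a dyadic partition of unity in $|t|+|x|$ to write
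$$(u,u_t)(t,x)=\sum_{R\in2^{\mathbb Z}}\big(R^{-\alpha}\psi^0_R(x/R),\ R^{-\alpha-1}\psi^1_R(x/R)\big).$$
Here the region $|x|\lesssim|t|$ is kept as a single piece. By the uniform bounds of Step 2, the pairs $(\psi_R^0,\psi_R^1)$ are bounded in $H^k\times H^{k-1}$, uniformly in $t$ and $R$. Therefore
$$N^{s_c-1}\|P_N\vec u(t)\|_2\lesssim\sum_R\min\big\{(NR)^{s_c-1},(NR)^{s_c-k}\big\}\lesssim1.$$
For $m=0$, take $\kappa=0$. For $m=1$, take $\sqrt\kappa$ to be a small dyadic number and apply \eqref{scale} with $K=\sqrt\kappa$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity, Int. Math. Res. Not. (1998), 253--283.

\bibitem{Br} P. Brenner, On scattering and everywhere defined scattering operators for nonlinear Klein-Gordon equations, J. Differential Equations 56 (1985), 310--344.

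\bibitem{Bu1} A. Bulut, Global well-posedness and scattering for the defocusing energy-supercritical cubic nonlinear wave equation, J. Funct. Anal. 263 (2012), 1609--1660.

\bibitem{Bu2} A. Bulut, The defocusing energy-supercritical cubic nonlinear wave equation in dimension five, Trans. Amer. Math. Soc. 367 (2015), 6017--6061.

\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, Finite-time blow-up for the real-valued defocusing energy-supercritical NLW, arXiv:2610.06678.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004), 987--1014.

\bibitem{Do} B. Dodson, Spacetime integral bounds for the energy-critical nonlinear wave equation, arXiv:2010.07771.

\bibitem{DL} B. Dodson and A. Lawrie, Scattering for radial, semi-linear, super-critical wave equations with bounded critical norm, arXiv:1407.8199.

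\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, Scattering for radial, bounded solutions of focusing supercritical wave equations, arXiv:1208.2158.

\bibitem{DR} T. Duyckaerts and T. Roy, Blow-up of the critical Sobolev norm for nonscattering radial solutions of supercritical wave equations on $\R^3$, arXiv:1506.00788.

\bibitem{DY} T. Duyckaerts and J. Yang, Blow-up of a critical Sobolev norm for energy-subcritical and energy-supercritical wave equations, arXiv:1703.05168.

\bibitem{GV} J. Ginibre and G. Velo, Time decay of finite energy solutions of the nonlinear Klein-Gordon and Schr\"odinger equations, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 43 (1985), 399--442.

\bibitem{IMN} S. Ibrahim, N. Masmoudi and K. Nakanishi, Scattering threshold for the focusing nonlinear Klein-Gordon equation, Anal. PDE 4 (2011), 405--460.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998), 955--980.

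\bibitem{KM} C. Kenig and F. Merle, Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications, Amer. J. Math. 133 (2011), 1029--1065.

\bibitem{KV1} R. Killip and M. Visan, The defocusing energy-supercritical nonlinear wave equation in three space dimensions, Trans. Amer. Math. Soc. 363 (2011), 3893--3934.

\bibitem{KV2} R. Killip and M. Visan, The radial defocusing energy-supercritical nonlinear wave equation in all space dimensions, Proc. Amer. Math. Soc. 139 (2011), 1805--1817.

\bibitem{MZ} C. Miao and J. Zheng, Scattering theory for energy-supercritical Klein-Gordon equation, arXiv:1211.4666.

\bibitem{Mo} C. S. Morawetz, Time decay for the nonlinear Klein-Gordon equations, Proc. Roy. Soc. London Ser. A 306 (1968), 291--296.

\bibitem{NO} M. Nakamura and T. Ozawa, Low energy scattering for nonlinear Schr\"odinger equations in fractional order Sobolev spaces, Rev. Math. Phys. 9 (1997), 397--410.

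\bibitem{Na} K. Nakanishi, Scattering theory for the nonlinear Klein-Gordon equation with Sobolev critical power, Int. Math. Res. Not. (1999), 31--60.

\bibitem{RS} T. Runst and W. Sickel, Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations, de Gruyter, Berlin, 1996.

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear scalar wave equation, arXiv:2610.19757.

\bibitem{Su} L. Susskind, Model of self-induced strong interactions, Phys. Rev. 165 (1968), 1535--1546.

\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, The nonlinear Schr\"odinger equation with combined power-type nonlinearities, Comm. Partial Differential Equations 32 (2007), 1281--1343.

\end{thebibliography}
\end{document}
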